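\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bX}{\mathbf X}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bz}{\mathbf z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
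\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1:}}

\title[The Keller--Rubinstein--Sternberg problem]{The Keller--Rubinstein--Sternberg problem for potentials with degenerate connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The vectorial Allen--Cahn equation is studied for a potential that vanishes on two manifolds. Its expected sharp interface limit consists of mean curvature flow, harmonic map heat flow in each phase, a minimal pair condition, and a transmission condition. The first three are proved with no assumption on the connections between the wells. The fourth is shown to be false in general, already for a polynomial potential. For analytic potentials whose connections are infinitesimally determined by their endpoints, it is recovered outside a nowhere dense set of minimal pairs. The starting point is a bound on the Euclidean length of almost minimizing curves for the degenerate metric of the potential.
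\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In many materials a stable phase is a continuum of states. A nematic liquid crystal has a director, and a grain of a polycrystal has an orientation. When two such phases coexist, one has to describe the motion of the surface between them, the evolution of the internal variable on each side, and the rule that couples the two sides. The basic diffuse interface model is
\begin{equation}\label{AC}
\partial_tu_\e=\Delta u_\e-\e^{-2}\nabla W(u_\e),
\end{equation}
where $u_\e$ takes values in $\R^M$ and $W\ge0$ vanishes on two manifolds $Z^-$ and $Z^+$.

This paper concerns the limit $\e\to0$, whose identification is known as the Keller--Rubinstein--Sternberg problem. The expected answer has four parts:
\begin{enumerate}[label=(\alph*)]
\item the interface moves by mean curvature;
\item on its two sides the limit is a harmonic map heat flow into $Z^\pm$;
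\item the two traces on the interface are the endpoints of a connection of least energy;
\item the normal derivatives satisfy the natural boundary condition associated with (c).
\end{enumerate}
Our contribution is to decide which of these survive for a general potential. Parts (a)--(c) always do. Part (d) does not: the traces can be pinned by the interface. For a large class of analytic potentials we prove that (d) holds away from a nowhere dense set of traces.

\subsection{Previous works}
Statements (a) and (b) were derived formally by Rubinstein, Sternberg, and Keller \cite{RSK1,RSK2}. At the level of the leading order energy, wells of positive dimension were treated by Sternberg \cite{Ste} and Ambrosio \cite{Amb}. Condition (c) appears at the next order. It was found by Lin, Pan, and Wang \cite{LPW} for minimizers, when $W$ is a function of the distance to the wells. The limiting system was studied by Lin and Wang \cite{LW} and, more recently, by X.~Wang \cite{W2}.

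Convergence to the whole system (a)--(d) is known for particular potentials with many symmetries. Bronsard and Stoth \cite{BS} considered radial solutions and two concentric circles. Matched expansions were justified by Fei, Wang, Zhang, and Zhang \cite{FWZZ} for the isotropic--nematic transition, by Fei, Lin, Wang, and Zhang \cite{FLWZ} for the two components of $O(n)$, and by Dong and Wang \cite{DW} for concentric spheres. The relative entropy method of Fischer, Laux, and Simon \cite{FLS} was brought to this subject by Laux and Liu \cite{LL}, and X.~Wang \cite{W1} used it to obtain (a)--(d) for $O(n)$. The result closest to ours is due to Liu \cite{Liu}. He proved (a)--(c) for arbitrary wells when $W$ is a truncated squared distance to them, so that the connections of least energy are segments. Condition (d) is not obtained there.

For general $W$ the connections are geodesics of the degenerate conformal factor $\sqrt{2W}$, and they are not explicit. In their work on wells that depend on the position, Cristoferi and Gravina \cite{CG} showed that explicit knowledge can be replaced by a uniform bound on the \emph{Euclidean} length of geodesics. Their bound also covers conformal factors that vanish on continua. The idea was developed further in \cite{CDP,DDFS}, and it is the one on which we build.

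\subsection{Statement of the main results}
We work on the torus $\T=\R^N/\mathbb Z^N$, $N\ge2$, under the following hypotheses.
\begin{enumerate}[label=(H.\arabic*)]
\item $W\in C^\infty(\R^M;[0,\infty))$ has zero set $Z=Z^-\cup Z^+$, where $Z^\pm$ are disjoint, compact, connected submanifolds without boundary;
\item the kernel of $D^2W(z)$ is $T_zZ$ for every $z\in Z$;
\item there is $R$ such that $Z\subset B_R$ and $q\cdot\nabla W(q)\ge0$ for $|q|\ge R$.
\end{enumerate}

\begin{definition}
Let $d_W(p,q)$ be the infimum of $\int\sqrt{2W(\gamma)}\,|\gamma'|$ over curves from $p$ to $q$, and let $\sigma=d_W(Z^-,Z^+)$. For a curve $U$ set $\cE(U)=\int\frac12|U'|^2+W(U)$. A \emph{minimal connection} is a curve $\Theta\colon\R\to\R^M$ with $\cE(\Theta)=\sigma$ and $\dist(\Theta(s),Z^\pm)\to0$ as $s\to\pm\infty$. It has limits at both ends (Lemma \ref{conn}), and $(\Theta(-\infty),\Theta(+\infty))$ is called a \emph{minimal pair}. The set of minimal pairs is denoted by $\cP\subset\bZ:=Z^-\times Z^+$.
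\end{definition}

Fix a smooth mean curvature flow $(\Gamma_t)_{t\in[0,T]}$ of closed embedded hypersurfaces that divide $\T$ into open sets $\Omega_t^\pm$. Let $r$ be the signed distance to $\Gamma_t$, positive in $\Omega_t^+$, and let $\nu=\nabla r$. Thus $\partial_tr=\Delta r$ on $\Gamma_t$. If $f\in H^1(\T\setminus\Gamma_t)$, we write $\mathbf f=(f^-,f^+)$ for its traces, $\nabla f$ for its gradient in $\T\setminus\Gamma_t$, and $\cD(f)=\frac12\int|\nabla f|^2$. Conditions (b)--(d) read
\begin{align}
&v\in Z^\pm,\qquad\partial_tv-\Delta v\perp T_vZ&&\text{in }\Omega_t^\pm,\label{hmf}\\
&\bv\in\cP&&\text{on }\Gamma_t,\label{mp}\\
&\partial_\nu v^-\cdot\zeta^-=\partial_\nu v^+\cdot\zeta^+\quad\text{for all }(\zeta^-,\zeta^+)\in T_{\bv}\cP&&\text{on }\Gamma_t.\label{tr}
\end{align}
For the weak form, call $V$ a \emph{variation} of $u(t)$ if $V\in H^1(\T\setminus\Gamma_t)\cap L^\infty$ and $V\in T_{u(t)}Z$ a.e., and set
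\[
\cL_t(V)=\int_\T\partial_tu\cdot V+\nabla u:\nabla V .
\]
Then \eqref{hmf} means that $\cL_t(V)=0$ when $\mathbf V=0$. Condition \eqref{tr} means that the same holds when $\mathbf V$ is tangent to $\cP$.

The initial data are measured by the relative entropy of \cite{FLS,Liu}. Choose $\delta\in(0,\frac12)$ such that $r$ is smooth on $\{|r|<3\delta\}$. Let $\eta$ be smooth, even, nonincreasing in $|r|$, equal to $1-r^2$ for $|r|\le\delta$ and to $0$ for $|r|\ge2\delta$. Put $\xi=\eta(r)\nabla r$ and
\begin{gather*}
\psi(q)=\min\{d_W(q,Z^-),\tfrac\sigma2\}+\tfrac\sigma2-\min\{d_W(q,Z^+),\tfrac\sigma2\},\\
e_\e=\tfrac12|\nabla u_\e|^2+\e^{-2}W(u_\e),\qquad\ell_\e=e_\e-\e^{-1}\xi\cdot\nabla\psi(u_\e),\qquad\cR_\e(t)=\int_\T\ell_\e(x,t)\,dx.
\end{gather*}

\begin{definition}
Lipschitz initial data with $|u_\e(0)|\le R$ are \emph{prepared} if $\sup_\e\cR_\e(0)<\infty$ and $u_\e(0)\to u_0$ in $L^2$, where $u_0\in Z^\pm$ a.e.\ in $\Omega_0^\pm$. They are \emph{well prepared} if, in addition, $u_0\in H^1(\T\setminus\Gamma_0)$ and $\cR_\e(0)\to\cD(u_0)$.
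\end{definition}

Such data are constructed in Section \ref{final}. The first theorem gives (a)--(c) for every potential.

\begin{theorem}\label{T1}
Assume \emph{(H.1)--(H.3)}, and let $u_\e$ solve \eqref{AC} with prepared data. Along a subsequence, $u_\e\to u$ in $C([0,T];L^2)$, where $\sup_t\cD(u(t))+\iint|\partial_tu|^2<\infty$ and:
\begin{itemize}
\item[$(i)$] for every $t$, $u(t)\in Z^\pm$ a.e.\ in $\Omega_t^\pm$;
\item[$(ii)$] for a.e.\ $t$, $\cL_t(V)=0$ for all variations $V$ with $\mathbf V=0$;
\item[$(iii)$] for every $t$, $\bu(t)\in\cP$ a.e.\ on $\Gamma_t$.
\end{itemize}
\end{theorem}

The second shows that (d) cannot be added to this list.

\begin{theorem}\label{T2}
Let $a=(\frac12,0,\frac12)$ and, for $(p,\tau)\in\R^3\times\R$, let
\begin{equation}\label{ex}
W(p,\tau)=\tfrac12\big(|p-a|^2-1\big)^2+\tfrac12\big(1+p_3^4+9p_1^2p_3^2\big)(1-\tau^2)^2 .
\end{equation}
Then \emph{(H.1)--(H.3)} and \emph{(H.4)} below hold. The minimal connections form, up to translations, a smooth circle, which their endpoints map diffeomorphically onto $\cP$. For the flat interface $\Gamma_t=\{x_N\in\{0,\frac12\}\}$ there are time-independent, well prepared solutions of \eqref{AC} whose limit is smooth up to the interface on both sides, satisfies \eqref{hmf} and \eqref{mp}, and violates \eqref{tr}.
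\end{theorem}

The third locates the failure. It uses one more hypothesis.
\begin{enumerate}[label=(H.4)]
\item For every minimal connection $\Theta$, the solutions of $\phi''=D^2W(\Theta)\phi$ that tend to $0$ at both ends are the multiples of $\Theta'$.
\end{enumerate}

\begin{theorem}\label{T3}
Let $W$ be real analytic and satisfy \emph{(H.1)--(H.4)}. There is a dense, relatively open set $\cP_0\subset\cP$, whose components are smooth submanifolds, with the following properties.
\begin{itemize}
\item[$(i)$] Let $u$ be as in Theorem \ref{T1}, and suppose that $\cR_\e(t)\to\cD(u(t))$ for a.e.\ $t$. Let $\bX$ be a smooth tangent field with compact support in $\cP_0$. Then, for a.e.\ $t$, $\cL_t(V)=0$ for all variations with $\mathbf V=a\,\bX(\bu)$, $a\in C^1(\Gamma_t)$.
\item[$(ii)$] Let $v$ solve \eqref{hmf}--\eqref{tr} on $[0,T]$, be smooth up to the interface on both sides, and have traces in $\cP_0$. If the data are well prepared and $u_0=v(0)$, then $u_\e\to v$ in $C([0,T];L^2)$ and $\cR_\e\to\cD(v)$ in $L^1(0,T)$.
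\end{itemize}
\end{theorem}

By Theorem \ref{T2}, statement $(i)$ is false with $\cP$ in place of $\cP_0$, even when $\cP$ is a circle.

\subsection{Sketch of the strategy}
A curve can travel along a well at no cost, so $d_W$ equals $\sigma$ on all of $\bZ$ and does not detect minimal pairs. Euclidean length does. In \cite{CG} the length of geodesics is bounded by using the quadratic behavior of $W$ near the wells and its positivity elsewhere. In Proposition \ref{length} we prove a version for parametrized curves that are only almost minimizing. It has an additional term, which measures the drift along the wells. On a normal segment of length $\rho$ this term is $O(\sqrt\rho)$, uniformly in $\e$. This gives compactness, condition (c), and the uniform exponential convergence of connections on which the later analysis rests. Condition (b) follows from the method of Chen and Struwe \cite{CS}.

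Heuristically, the interface carries an energy $\e^{-1}f(u^-,u^+)$, where $f\ge0$ vanishes on $\cP$, and (d) says that $\e^{-1}\nabla f$ becomes normal to $\cP$. Suppose that $\cP=\{w=0\}$ and $f=w^4+9p^2w^2$. Near $p=0$ the sublevel sets of $f$ have a notch, and the bulk can pull the traces into it. The notch has size $\e^{1/3}$ and stores an energy of order $\e^{1/3}$, but its walls exert a tangential force of order one. This is the mechanism of Theorem \ref{T2}. It is related to pinning by wiggly energies \cite{ACJ} and to the failure of Thom's condition $a_f$.

There is no such force in the direction of a vector field $\bX$ with $|\bX\cdot\nabla f|\le Cf$. Smooth fields of this kind may be too few. We obtain Lipschitz ones from the stratifications of Mostowski \cite{Mos} and Parusi\'nski \cite{Par}. Each is turned into a test function for \eqref{AC} that is nonlocal along normal segments. This proves (d) up to an error bounded by the loss of energy in the limit. A uniqueness argument based on the energy inequality, in the spirit of \cite{Str2}, then shows that there is no loss.

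\subsection{A discussion on the assumptions}
Hypothesis (H.4) is the usual nondegeneracy of a connection with \emph{prescribed} endpoints; see \cite{Sch}. It allows bounded Jacobi fields that are not tangent to any family of connections, and it allows $\cP$ to be singular. For instance, it holds if $p_3^4+9p_1^2p_3^2$ in \eqref{ex} is replaced by any analytic function $f\ge0$ that is compatible with (H.3) and has a zero on the sphere $|p-a|=1$. Then $\cP$ is a copy of the zero set of $f$ on that sphere.

We do not know whether (H.4) can be dropped from Theorem \ref{T3}, and we do not determine the law that replaces \eqref{tr} on $\cP\setminus\cP_0$. As in \cite{FLWZ,Liu}, all results concern a time interval on which the mean curvature flow is smooth.

\subsection{Outline of the paper}
Section \ref{prel} collects the tools, and Section \ref{sec:length} contains the length bound. Theorems \ref{T1}, \ref{T2}, and \ref{T3} are proved in Sections \ref{sec:T1}, \ref{sec:T2}, and \ref{sec:T3}.

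\section{Preliminaries}\label{prel}
Constants $C,c>0$ do not depend on $\e$. Throughout, $\varphi\in C_c^\infty((-2,2);[0,1])$ is even and equal to $1$ on $[-1,1]$.

\subsection{The potential near the wells}
Let $d=\dist(\cdot,Z)$. Let $P$ be a smooth, compactly supported field of symmetric matrices such that $P(z)$ is the orthogonal projection onto $T_zZ$ for $z\in Z$. By (H.2), $PD^2W=0$ on $Z$. Taylor expansion at the nearest point of $Z$ gives, on bounded sets,
\begin{equation}\label{W}
cd^2\le W\le Cd^2,\qquad|P\nabla W|\le CW,\qquad D^2W\ge-Cd,
\end{equation}
and $|\nabla W|\ge cd$ near $Z$. By (H.3), $W\ge c\min\{d^2,1\}$ on $\R^M$. Also by (H.3), solutions of \eqref{AC} with $|u_\e(0)|\le R$ satisfy $|u_\e|\le R$, and they are smooth for $t>0$.

If $G(q,\phi)$ is smooth and vanishes to second order at $\phi=0$, then
\begin{equation}\label{G}
|G(q,\phi)-G(z,\phi)|\le C|q-z||\phi|^2
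\end{equation}
on bounded sets. This applies to $W_2(q,\phi)=W(q+\phi)-W(q)-\nabla W(q)\cdot\phi$. Note that $W_2(z,\phi)=W(z+\phi)$ for $z\in Z$.

\subsection{Lipschitz truncation and stratification}
We use Kirszbraun's extension theorem between Hilbert spaces. We also use Lipschitz truncation \cite[Section 6.6.3]{EG} in the following form. For a Lipschitz function $f$ on a closed manifold there is $\tilde f$ with
\begin{equation}\label{trunc}
\operatorname{Lip}(\tilde f)\le C,\qquad|\{\tilde f\ne f\}|\le C\int_{\{|\nabla f|>1\}}|\nabla f|.
\end{equation}
It is obtained, on each component, by extending $f$ from the set where the maximal function of $|\nabla f|$ is at most $2$.

The next statement is Parusi\'nski's existence theorem for Lipschitz stratifications, together with their extension property \cite[Section 1]{Par}.

\begin{theorem}\label{strat}
Let $E\subset\R^n$ be compact and subanalytic, and let $E_1,\dots,E_k$ be compact subanalytic subsets. There are closed sets $\emptyset=E^{-1}\subset E^0\subset\dots\subset E^m=E$ such that each $E^j\setminus E^{j-1}$ is empty or a smooth manifold of dimension $j$. Call the components of these manifolds strata. Each $E_i$ is a union of strata. Every Lipschitz vector field on $E^j$ that is tangent to the strata extends to a Lipschitz vector field on $E$ that is tangent to the strata.
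\end{theorem}

\subsection{Two elementary inequalities}

\begin{lemma}\label{freeze}
Let $F\ge0$ be smooth on an open set, and let $Y$ be a Lipschitz field with $|Y\cdot\nabla F|\le CF$. Then $|\nabla F|+|D^2F\,Y|\le C\sqrt F$ on compact subsets.
\end{lemma}

\begin{proof}
The bound on $\nabla F$ is Glaeser's inequality. It makes $\sqrt F$ locally Lipschitz. Fix $x$ and let $j(x')=Y(x)\cdot\nabla F(x')$. For $|x'-x|\le\rho$,
\[
|j(x')|\le CF(x')+C\rho\sqrt{F(x')}\le C(F(x)+\rho^2).
\]
By Taylor's formula, $\rho|\nabla j(x)|\le C(F(x)+\rho^2)$ for all small $\rho$. Optimize in $\rho$.
\end{proof}

\begin{lemma}\label{normal}
Let $K$ be a submanifold, and let $v(t)\in K$ and $n(t)\perp T_{v(t)}K$ be smooth in $t$. If $q=v(t)+w\in K$, $|w|$ is small, and $\zeta\in T_qK$, then
\[
|n\cdot w|\le C|w|^2,\qquad|n'\cdot w+n\cdot(\zeta-v')|\le C|w|(|w|+|\zeta-v'|).
\]
\end{lemma}

\begin{proof}
Let $\pi$ be the nearest point projection onto $K$, and let $j(t,w)=n(t)\cdot(\pi(v(t)+w)-v(t))$. Then $j$ and $\partial_tj$ are $O(|w|^2)$, and $\nabla_wj=O(|w|)$. The two quantities in the statement are $j$ and $\partial_tj+\nabla_wj\cdot(\zeta-v')$.
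\end{proof}

\section{Length of almost minimizing curves}\label{sec:length}

Set $\psi_0=\min\{\psi,\sigma-\psi\}$.

\begin{lemma}\label{psi}
We have $\psi^{-1}(0)=Z^-$, $\psi^{-1}(\sigma)=Z^+$, and $|\psi(p)-\psi(q)|\le d_W(p,q)$. Moreover, $cW\le\psi_0\le CW$ on $\overline B_R$.
\end{lemma}

\begin{proof}
The sets $\{d_W(\cdot,Z^\pm)<\sigma/2\}$ are disjoint, so $\psi_0=\min\{d_W(\cdot,Z),\sigma/2\}$. If $p$ lies in one of these sets and $q$ in the other, the Lipschitz bound is the triangle inequality. Otherwise one of the two minima in the definition of $\psi$ equals $\sigma/2$ at both points. A segment to the nearest point of $Z$ gives $d_W(\cdot,Z)\le Cd^2$ on $\overline B_R$. Any curve from $q$ to $Z$ crosses all the level sets of $d$ below $d(q)$, which gives $d_W(\cdot,Z)\ge c\min\{d^2,1\}$.
\end{proof}

For a curve $U$ on an interval we define the \emph{excess}
\[
\cX(U)=\int\lambda_U,\qquad\lambda_U=\tfrac12|U'|^2+W(U)-(\psi\circ U)'\ge0.
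\]
Thus $\cE(U)\le\sigma+\cX(U)$, and $\psi\circ U$ never decreases by more than $\cX(U)$.

\begin{proposition}\label{length}
For every $U\in H^1((a,b);\overline B_R)$,
\[
\int_a^b|U'|\le C\min\big\{\dist(U(a),Z^+),\dist(U(b),Z^-)\big\}+C\sqrt{(b-a)\,\cX(U)}.
\]
\end{proposition}

\begin{proof}
Let $\Psi(q)=\int_0^{\psi(q)}\min\{t,\sigma-t\}^{-1/2}\,dt$. On $\overline B_R\setminus Z$ the local Lipschitz constant of $\Psi$ is at most $\sqrt{2W/\psi_0}\le C$. Since $\Psi$ is continuous and constant on each well, it is Lipschitz on $\overline B_R$. Its minimum is attained on $Z^-$ and its maximum on $Z^+$.

Write $e_U=\frac12|U'|^2+W(U)$. At a.e.\ point where $\lambda_U<e_U/2$ we have $(\psi\circ U)'>e_U/2$. Hence $U\notin Z$ there, and
\[
(\Psi\circ U)'=\frac{(\psi\circ U)'}{\sqrt{\psi_0(U)}}\ge c\sqrt{e_U}\ge c|U'|.
\]
At the other points $|U'|\le2\sqrt{\lambda_U}$, and so $(\Psi\circ U)'\ge-C\sqrt{\lambda_U}$. In both cases $c|U'|\le(\Psi\circ U)'+C\sqrt{\lambda_U}$. Integrate and use the Cauchy--Schwarz inequality.
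\end{proof}

We call a curve \emph{centered} if $\psi(U(0))\in[\sigma/4,3\sigma/4]$. Every minimal connection has a centered translate.

\begin{lemma}\label{conn}
\begin{itemize}
\item[$(i)$] Minimal connections solve $\Theta''=\nabla W(\Theta)$ and lie in $\overline B_R$. There is $\kappa_0>0$ such that the centered ones satisfy $|\Theta(s)-\Theta(\pm\infty)|+|\Theta'(s)|\le Ce^{-\kappa_0|s|}$ for $\pm s\ge0$.
\item[$(ii)$] Let $U_n$ be centered curves in $\overline B_R$, defined on intervals that exhaust $\R$, with $\cX(U_n)\to0$. Then a subsequence converges locally uniformly to a minimal connection.
\item[$(iii)$] Two centered minimal connections with the same value at $0$ coincide.
\end{itemize}
\end{lemma}

\begin{proof}
Every curve from $Z^-$ to $Z^+$ has energy at least $\sigma$. So a minimal connection $\Theta$ solves the Euler--Lagrange equation and has zero excess. In particular $|\Theta'|^2=2W(\Theta)$. By (H.3), $|\Theta|^2$ is convex where it exceeds $R^2$, whence $|\Theta|\le R$.

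Any centered curve in $\overline B_R$ with zero excess satisfies $(\psi\circ\Theta)'\ge W(\Theta)\ge c\psi_0(\Theta)$. It therefore approaches $Z^\pm$ at a uniform exponential rate as $s\to\pm\infty$, and it is a minimal connection. Proposition \ref{length} on half-lines now gives $(i)$.

In $(ii)$ the energies are bounded, and the limit has zero excess by lower semicontinuity. In $(iii)$, gluing the left half of one connection to the right half of the other gives a curve with zero excess. This curve is smooth, so the two velocities at $0$ agree.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{sec:T1}

\subsection{The relative entropy}
Let $B$ be a smooth vector field on $\T\times[0,T]$ that equals $-\partial_tr\,\nabla r$ on $\{|r|\le2\delta\}$. Its flow $\Phi_t$ maps $\Omega_0^\pm$ onto $\Omega_t^\pm$. Write $\dot f=\partial_tf+\nabla f\,B$. Near $\Gamma_t$ we use coordinates $(y,r)$ for the point $y+r\nu(y)$, and $\nabla'$ is the part of the gradient orthogonal to $\nu$. By Lemma \ref{psi},
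\begin{equation}\label{slice}
\ell_\e\ge(1-\eta)e_\e\ \text{ on }\T,\qquad2\ell_\e\ge\tfrac12|\nabla'u_\e|^2+\lambda_\e\ \text{ on }\{|r|<\delta\},
\end{equation}
where $\lambda_\e=\frac12|\partial_ru_\e|^2+\e^{-2}W(u_\e)-\e^{-1}\partial_r\psi(u_\e)\ge0$. The curve $s\mapsto u_\e(y,r_0+\e s)$ has excess $\e\int\lambda_\e\,dr$.

At a.e.\ point, $|\partial\psi(u_\e)|\le\sqrt{2W(u_\e)}\,|\partial u_\e|$ for every space-time derivative $\partial$. Hence there is a measurable $g_\e$ with $\partial\psi(u_\e)=\e g_\e\cdot\partial u_\e$ for all $\partial$, and $|g_\e|^2\le2\e^{-2}W(u_\e)$. Put
\begin{gather*}
A_\e=\nabla u_\e-g_\e\otimes\xi,\qquad Q_\e=\e^{-2}W(u_\e)-\tfrac12\eta^2|g_\e|^2,\\
\omega=B\cdot\xi+\Div\xi=\eta(\Delta r-\partial_tr)+\eta'.
\end{gather*}
Since $\Delta r-\partial_tr=O(|r|)$, we have
\begin{equation}\label{AQ}
\ell_\e=\tfrac12|A_\e|^2+Q_\e,\qquad(\omega^2+\min\{r^2,1\})|g_\e|^2\le CQ_\e.
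\end{equation}
The following is a form of the computation in \cite{FLS,LL}. We will need the exact expression of the quadratic terms.

\begin{lemma}\label{id}
For a.e.\ $t$,
\[
\frac{d\cR_\e}{dt}=\int_\T-|\dot u_\e|^2+\dot u_\e\cdot(A_\e B+\omega g_\e)+\ell_\e\Div B-A_\e^TA_\e:\nabla B .
\]
In particular, $\sup_t\cR_\e+\iint|\dot u_\e|^2\le C$ for prepared data.
\end{lemma}

\begin{proof}
We drop the index $\e$. By \eqref{AC},
\begin{equation}\label{stress}
\Div(eI-\nabla u^T\nabla u)=-\nabla u^T\partial_tu .
\end{equation}
Therefore
\[
\frac d{dt}\int e=-\int|\partial_tu|^2=\int-\partial_tu\cdot\dot u+e\Div B-\nabla u^T\nabla u:\nabla B.
\]
On the support of $\xi$ we have $\dot r=0$. Hence $\dot\xi=-\nabla B^T\xi$ and $\xi\cdot\nabla B\,\xi=0$. With $\psi_\e=\psi(u)/\e$, the transport formula and an integration by parts give
\[
-\frac d{dt}\int\xi\cdot\nabla\psi_\e=\int g\cdot\dot u\,\Div\xi-\xi\cdot\nabla\psi_\e\Div B+\nabla\psi_\e\cdot(\nabla B+\nabla B^T)\xi .
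\]
Add the two identities, and substitute $\nabla u=A+g\otimes\xi$, $\nabla\psi_\e=A^Tg+|g|^2\xi$, and $\partial_tu=\dot u-AB-(B\cdot\xi)g$. The terms containing $A^Tg$ cancel, and the formula follows. The bound is a consequence of \eqref{AQ} and Gronwall's lemma.
\end{proof}

\subsection{Compactness}
Proposition \ref{length} on normal segments gives
\[
\int_{-\delta}^\delta|\partial_ru_\e|\,dr\le C+C\Big(\int_{-\delta}^\delta\ell_\e\,dr\Big)^{1/2}.
\]
Together with \eqref{slice}, this bounds $u_\e(t)$ in $W^{1,1}(\T)$, uniformly in $t$. Moreover, $u_\e\circ\Phi_t$ is bounded in $H^1(0,T;L^2)$ and in $L^\infty$. By the Ascoli--Arzel\`a theorem, a subsequence converges in $C([0,T];L^2)$ to some $u$, and $\dot u_\e\rightharpoonup\dot u$ in $L^2$. By \eqref{slice}, $u\in Z$ a.e. For a.e.\ $x$ the map $t\mapsto u(\Phi_t(x),t)$ is continuous, so it stays in one well. This proves $(i)$.

\subsection{The equation in the bulk}
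We follow \cite{CS,Str1}. Let $\mathcal O=\{(x,t):0<t<T,\ x\notin\Gamma_t\}$. Locally in $\mathcal O$, the quantities $\sup_t\int e_\e$ and $\iint|\partial_tu_\e|^2$ are bounded. We may assume that $e_\e\,dx\,dt$ converges weakly to a measure $\mu$ in $\mathcal O$.

\step1 We have
\[
(\partial_t-\Delta)e_\e=-|\nabla^2u_\e|^2-2\e^{-2}\sum_jD^2W(u_\e)\partial_ju_\e\cdot\partial_ju_\e-\e^{-4}|\nabla W(u_\e)|^2 .
\]
Near $Z$ use $D^2W\ge-Cd$, $|\nabla W|\ge cd$, and Young's inequality. Away from $Z$ use $\e^{-2}\le Ce_\e$. This gives
\begin{equation}\label{boch}
(\partial_t-\Delta)e_\e+|\nabla^2u_\e|^2+c\e^{-4}d(u_\e)^2\le Ce_\e^2 .
\end{equation}
Fix $(x_0,t_0)\in\mathcal O$, and a cut-off $\chi(x)$ that equals $1$ near $x_0$ and is supported in a small ball. Let $G$ be the backward heat kernel with pole $(x_1,t_1)$ close to $(x_0,t_0)$. Test \eqref{stress} with $\chi^2\nabla G$. Up to terms containing $\nabla\chi$,
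\[
\frac d{dt}\int\chi^2e_\e G=-\int\chi^2G\,|\partial_tu_\e+\nabla u_\e\nabla\log G|^2+\frac1{2(t_1-t)}\int\chi^2|\nabla u_\e|^2G .
\]
The omitted terms are handled by Young's inequality, since $G$ and $\nabla G$ are bounded on the support of $\nabla\chi$. We obtain Struwe's monotonicity formula
\begin{equation}\label{mono}
\frac d{dt}\Big[(t_1-t)\int\chi^2e_\e G\Big]\le C .
\end{equation}

\step2 Let $\mathcal C_\rho=B_\rho(x_0)\times(t_0-\rho^2,t_0+\rho^2)$. We claim that there is $\eta_0>0$ with the following property: if $\limsup_{\rho\to0}\rho^{-N}\mu(\mathcal C_\rho)<\eta_0$, then $e_\e$ is bounded near $(x_0,t_0)$, uniformly for small $\e$.

For poles in $\mathcal C_\rho$ and $t\in(t_0-3\rho^2,t_0-2\rho^2)$ we have $G\le C\rho^{-N}\exp(-|x-x_0|^2/32\rho^2)$. Sum over dyadic annuli. If first $\rho$ and then $\e$ are small, the bracket in \eqref{mono} has mean at most $C\eta_0$ over these times. By \eqref{mono} it is at most $C\eta_0$ at all later times. Hence $\varrho^{-N}\iint e_\e\le C\eta_0$ on every backward cylinder of radius $\varrho$ contained in $\mathcal C_{\rho/2}$.

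Now maximize the product of $e_\e$ and the squared parabolic distance to the parabolic boundary of $\mathcal C_{\rho/2}$. If the maximum is large, there is such a cylinder on which $e_\e\le4\varrho^{-2}$, with $e_\e=\varrho^{-2}$ at its top center. By \eqref{boch} and the mean value inequality, $\varrho^{-2}\le C\eta_0\varrho^{-2}$. This is impossible for small $\eta_0$, and the claim follows.

\step3 Let $\Sigma$ be the relatively closed set of points of $\mathcal O$ near which $e_\e$ is not uniformly bounded. By Step 2 and Vitali's lemma, a compact part of $\Sigma$ is covered by finitely many cylinders with arbitrarily small radii $\rho_i$ and $\sum\rho_i^N\le C$. So there are cut-offs $\chi_k$, equal to $1$ near this compact set, with $|\operatorname{supp}\chi_k|\to0$ and $\iint|\nabla\chi_k|^2\le C$. In particular $|\Sigma|=0$.

By \eqref{boch}, $\nabla^2u_\e$ and $\e^{-2}d(u_\e)$ are bounded in $L^2_{\rm loc}(\mathcal O\setminus\Sigma)$. Thus $\e^{-2}W(u_\e)\to0$ in $L^1_{\rm loc}(\mathcal O\setminus\Sigma)$, and \eqref{W} gives $P(u)(\partial_tu-\Delta u)=0$ there. Test this with $(1-\chi_k)\zeta$, where $\zeta\in C_c^\infty(\mathcal O;\R^M)$, and let $k\to\infty$. We get
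\begin{equation}\label{weak}
\int_0^T\cL_t(P(u)\zeta)\,dt=0 .
\end{equation}

The functions $\sqrt{Q_\e}$ are bounded in $L^2$ and tend to zero in measure. Along a subsequence, $\sqrt{Q_\e(t)}\to0$ in $L^1(\T)$ for a.e.\ $t$. By \eqref{AQ},
\begin{equation}\label{Aw}
A_\e(t)\rightharpoonup\nabla u(t),\qquad\omega g_\e(t)\rightharpoonup0\qquad\text{in }L^2(\T)\text{ for a.e.\ }t.
\end{equation}
Hence $\cD(u(t))\le C$ for a.e.\ $t$, and then for all $t$ by lower semicontinuity. Also $\partial_tu=\dot u-\nabla u\,B\in L^2$. Applying \eqref{weak} to a countable dense family gives $\cL_t(P(u)\zeta)=0$ for a.e.\ $t$ and all $\zeta\in C_c^\infty(\T\setminus\Gamma_t)$. A variation with zero traces is a limit, in $H^1$ and boundedly a.e., of such maps $\zeta$. This proves $(ii)$.

\subsection{The minimal pair condition}
Fix $t$. By Fubini's theorem and Fatou's lemma, for a.e.\ $y\in\Gamma_t$ the following holds along a subsequence depending on $y$. We have $\int_{-\delta}^\delta\lambda_\e(y,r)\,dr\le m<\infty$, and $u_\e(y,\cdot)\to u(y,\cdot)$ a.e. Moreover, $u(y,r)\in Z^\pm$ for $\pm r>0$, and $u(y,r)\to u^\pm(y)$ as $r\to0^\pm$.

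By continuity there are $r_\e\to0$ with $\psi(u_\e(y,r_\e))=\sigma/2$. By Lemma \ref{conn}, a subsequence of $U_\e(s)=u_\e(y,r_\e+\e s)$ converges to a minimal connection $\Theta$. For $\rho,s>0$ and small $\e$, Proposition \ref{length} gives
\[
|u_\e(y,\rho)-U_\e(s)|\le C\dist(U_\e(s),Z^+)+C\sqrt{(\rho-r_\e)\,m}.
\]
Let $\e\to0$, then $s\to\infty$, and then $\rho\to0$. This yields $u^+(y)=\Theta(+\infty)$. In the same way $u^-(y)=\Theta(-\infty)$, which proves $(iii)$. \qed

\subsection{The energy inequality}
We record a consequence for later use. By \eqref{Aw}, for a.e.\ $t$,
\begin{equation}\label{def}
\dd(t):=\limsup_{\e\to0}\cR_\e(t)-\cD(u(t))=\limsup_{\e\to0}\int_\T\tfrac12|A_\e-\nabla u|^2+Q_\e\ \ge0 .
\end{equation}
Let $\cS_t$ be the symmetric bilinear form with $\cS_t(f,f)=\int\frac12|\nabla f|^2\Div B-\nabla f^T\nabla f:\nabla B$.

\begin{lemma}\label{ei}
For well prepared data and a.e.\ $t$,
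\[
\cD(u(t))+\dd(t)\le\cD(u_0)+\int_0^t\Big[-\int_\T\partial_tu\cdot\dot u+\cS(u,u)+C\dd\Big].
\]
\end{lemma}

\begin{proof}
Integrate Lemma \ref{id} in time. Write $\dot u_\e=\dot u+\alpha_\e$ and $A_\e B+\omega g_\e=\nabla u\,B+\beta_\e$. Both $\alpha_\e$ and $\beta_\e$ tend to zero weakly in $L^2$, so the terms that are linear in them disappear. Further,
\[
-|\alpha_\e|^2+\alpha_\e\cdot\beta_\e\le|\beta_\e|^2\le C(|A_\e-\nabla u|^2+Q_\e).
\]
Expand the remaining terms around $\nabla u$ in the same way, and use \eqref{def} and Fatou's lemma for upper limits.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{sec:T2}

Write $f(p)=p_3^4+9p_1^2p_3^2$ and $K=\{|p-a|=1\}$.

\step1 (\emph{the potential}). Hypotheses (H.1) and (H.2) hold with $Z^\pm=K\times\{\pm1\}$. Since $p\cdot\nabla f=4f$ and $f\le3|p|^4$,
\[
(p,\tau)\cdot\nabla W\ge2(|p-a|^2-1)\,p\cdot(p-a)-\tfrac32|p|^4+2\tau^2(\tau^2-1).
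\]
The right-hand side tends to $+\infty$ at infinity, so (H.3) holds. We have $\cE\ge\int|1-\tau^2||\tau'|$, and the cases of equality are explicit. Thus $\sigma=4/3$, and the minimal connections are the translates of $(k,\tanh s)$, with $k$ in the circle $K\cap\{p_3=0\}$.

Along these connections $f$ and $\nabla f$ vanish. So $D^2W$ is block diagonal, and its $p$-block is nonnegative. For a Jacobi field that tends to zero, the squared norm of the $p$-component is then convex, hence zero. The $\tau$-component solves a scalar equation and is a multiple of $\tanh'$. This is (H.4).

\step2 (\emph{a constrained problem}). For $\zeta=(\zeta_1,\zeta_3)$, let $k(\zeta)\in K$ be the point with $(p_1,p_3)=\e^{1/3}\zeta$ and $p_2>0$. Let $\vartheta(\zeta)$ be its spherical distance from the great circle $K\cap\{p_2=0\}$. Then $\sin^2\vartheta=\frac12+\e^{1/3}(\zeta_1+\zeta_3)+O(\e^{2/3})$. Locally uniformly in $\zeta$,
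\begin{equation}\label{red}
\frac2{3\e}\sqrt{1+f(k(\zeta))}+2\vartheta(\zeta)^2=\frac2{3\e}+\frac{\pi^2}8+\e^{1/3}\mathsf E(\zeta)+O(\e^{2/3}),
\end{equation}
where $\mathsf E(\zeta)=\frac13(\zeta_3^4+9\zeta_1^2\zeta_3^2)+\pi(\zeta_1+\zeta_3)$.

For $\zeta=(3\pi)^{1/3}(\alpha,-\beta)$, the function $\mathsf E$ is a positive multiple of $\beta^4+9\alpha^2\beta^2+\alpha-\beta$. For $\beta>0$ this is strictly convex in $\alpha$, with minimum $\beta^4-\beta-1/(36\beta^2)$. The derivative of the last expression is $4\beta^{-3}(\beta^3-\frac16)(\beta^3-\frac1{12})$. Hence $\mathsf E$ has a strict local minimum $\zeta^*$. Fix a closed disc $\mathcal B$, centered at $\zeta^*$, in which $\zeta^*$ is the only minimizer.

Minimize $E_\e=\int_0^{1/4}\frac12|p'|^2+\frac12|\tau'|^2+\e^{-2}W(p,\tau)$ subject to
\[
\tau(0)=0,\qquad p_2(\tfrac14)=0,\qquad p_2(0)\ge0,\qquad\e^{-1/3}(p_1(0),p_3(0))\in\mathcal B.
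\]
A minimizer $(p,\tau)$ exists. Replacing $\tau$ by $\min\{|\tau|,1\}$, we may assume that $0\le\tau\le1$.

Let $l=\e^{3/4}$. As a competitor take $p=k(\zeta^*)$ on $[0,l]$, followed by the shortest geodesic of $K$ to $\{p_2=0\}$, and $\tau=\tanh(\sqrt{1+f(k(\zeta^*))}\,x/\e)$. By \eqref{red},
\begin{equation}\label{up}
\min E_\e\le\frac2{3\e}+\frac{\pi^2}8+\e^{1/3}\mathsf E(\zeta^*)+o(\e^{1/3}).
\end{equation}

\step3 (\emph{the constraints are inactive}). Let $G=\int_\tau^1(1-t^2)\,dt\le(1-\tau^2)^2$ and $j(x)=e^{(x-l)/2\e}$. For $m\ge1$, on $[0,l]$,
\[
\tfrac12|\tau'|^2+\frac{m^2}{2\e^2}(1-\tau^2)^2\ge-(1-j)\frac m\e G'+j\frac m{2\e^2}G=-\frac m\e\big((1-j)G\big)' .
\]
Therefore
\begin{equation}\label{low}
\int_0^l\tfrac12|\tau'|^2+\frac{m^2}{2\e^2}(1-\tau^2)^2\ge\frac{2m}{3\e}\big(1-e^{-l/2\e}\big).
\end{equation}
Taking $m=1$ and using \eqref{up}, we find $\int_0^{1/4}|p'|^2+\e^{-2}\dist(p,K)^2\le C$. Hence $\dist(p,K)\le C\e^{1/2}$ everywhere, and $|p-p(0)|\le C\e^{3/8}$ on $[0,l]$.

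Let $\zeta_\e=\e^{-1/3}(p_1(0),p_3(0))$. Then $|p(0)-k(\zeta_\e)|\le C\e^{1/2}$, and in particular $p_2(0)>0$. Projecting $p$ radially onto $K$ gives
\[
\int_0^{1/4}\tfrac12|p'|^2\ge2\vartheta(\zeta_\e)^2-C\e^{1/2}.
\]
Where $(p_1,p_3)=O(\e^{1/3})$ we have $|\nabla f|\le C\e$. Thus $f(p)\ge f(k(\zeta_\e))-C\e^{11/8}$ on $[0,l]$. Now use \eqref{low} with $m^2=1+\min_{[0,l]}f(p)$, and then \eqref{red}:
\begin{equation}\label{low2}
\min E_\e\ge\frac2{3\e}+\frac{\pi^2}8+\e^{1/3}\mathsf E(\zeta_\e)-C\e^{3/8}.
\end{equation}
Comparison with \eqref{up} shows that $\zeta_\e\to\zeta^*$. For small $\e$ the constraints on $p(0)$ are inactive. So the minimizer solves the Euler--Lagrange equation, with $p'(0)=0$ and with $p_1'=p_3'=\tau'=0$ at $\frac14$.

\step4 (\emph{the limit}). The potential is even in $p_2$ and in $\tau$. Extend the minimizer by
\[
u_\e(\tfrac12-x)=(p_1,-p_2,p_3,\tau)(x),\qquad u_\e(-x)=(p,-\tau)(x).
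\]
This is a smooth $1$-periodic solution. As a function of $x=x_N$ it is a stationary solution of \eqref{AC}, and $|u_\e|\le R$ by (H.3). Take $\Omega^+=\{0<x_N<\frac12\}$.

By \eqref{up} and \eqref{low}, $\limsup\int_0^{1/4}\frac12|p'|^2\le\pi^2/8$. So $p$ converges on $[0,\frac14]$ to the shortest geodesic from $k_+=(0,2^{-1/2},0)$ to $\{p_2=0\}$. Also $\tau\to1$ in $L^2(0,\frac14)$. Thus $u_\e\to u=(\bar p,\pm1)$ in $\Omega^\pm$. Here $\bar p$ is even, and on $[0,\frac12]$ it runs with speed $\pi$ along the shortest geodesic from $k_+$ to $-k_+$.

This limit satisfies \eqref{hmf} and \eqref{mp}. The circle $K\cap\{p_3=0\}$ has tangent $(\sqrt2,1,0)$ at $k_+$, while
\[
\bar p'(0^+)=-\bar p'(0^-)=-\pi\big(\tfrac12,2^{-1/2},\tfrac12\big).
\]
The two sides of \eqref{tr} are therefore $\pi\sqrt2$ and $-\pi\sqrt2$, and \eqref{tr} fails.

It remains to check that the data are well prepared. By \eqref{up} and \eqref{low2}, $\int e_\e=2\sigma/\e+\pi^2/2+o(1)$, and $\pi^2/2=\cD(u)$. Integrating by parts,
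\[
\cR_\e=\int_\T e_\e-\frac{2\sigma}\e+\frac1\e\int_\T\big(\psi(u_\e)-\sigma1_{\Omega^+}\big)\Div\xi .
\]
Since $\pm\tau\ge0$ in $\Omega^\pm$, we have $|\psi(u_\e)-\sigma1_{\Omega^+}|\le CW(u_\e)\le C\e^2e_\e$. Also $|\Div\xi|\le C|r|$. By \eqref{up} and \eqref{low}, $\int_{\{|r|>l\}}e_\e\le C$. The last term is thus $O(l+\e)$, and $\cR_\e\to\cD(u)$. \qed

\section{Proof of Theorem \ref{T3}}\label{sec:T3}

\subsection{Broken connections}
Let $\cK$ be the set of values at $0$ of the centered minimal connections. It is compact by Lemma \ref{conn}. Fix $\kappa\in(0,\kappa_0]$ such that $\kappa^2$ is smaller than all positive eigenvalues of $D^2W$ on $Z$. Let $C^k_\kappa$ be the space of maps on a half-line whose derivatives up to order $k$ are $O(e^{-\kappa|s|})$.

\begin{lemma}\label{pos}
Let $\Theta$ be a minimal connection, and let $\mathcal Q(\phi)=\int_\R|\phi'|^2+D^2W(\Theta)\phi\cdot\phi$. If $\phi'\in L^2$, $\phi(0)=0$, and $\mathcal Q(\phi)\le0$, then $\phi=0$.
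\end{lemma}

\begin{proof}
If $\phi'\in L^2$, then $|\phi(s)|^2=o(|s|)$. Since $D^2W(\Theta)\ge-Ce^{-\kappa|s|}$, the value $\mathcal Q(\phi)\in(-\infty,\infty]$ is well defined. By minimality, $\mathcal Q\ge0$ on compactly supported maps. Multiplying by $\varphi(s/L)$ and letting $L\to\infty$ extends this to all $\phi$ with $\phi'\in L^2$. Under our assumptions, both $\phi1_{\{s>0\}}$ and $\phi1_{\{s<0\}}$ therefore minimize $\mathcal Q$. They solve the Jacobi equation on $\R$ and vanish on a half-line, so they are zero.
\end{proof}

\begin{proposition}\label{broken}
There are a neighborhood $O$ of $\cK$, a number $s_0>0$, a smooth map $\Pi\colon\R^M\to\R^M$ that is the identity on $Z$, and continuous curves $\Theta_q$, $q\in O$, such that:
\begin{itemize}
\item[$(i)$] $\Theta_q(0)=q$, $\Theta_q''=\nabla W(\Theta_q)$ for $s\ne0$, and $\Theta_q$ is a minimal connection if $q\in\cK$;
\item[$(ii)$] $\Theta_q$ has limits $z^\pm(q)\in Z^\pm$, and $\Pi(\Theta_q(s))=z^\pm(q)$ for $\pm s\ge s_0$;
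\item[$(iii)$] the maps $q\mapsto(z^\pm(q),\Theta_q-z^\pm(q))\in Z^\pm\times C^2_\kappa(\R_\pm)$ are smooth, and analytic if $W$ is.
\end{itemize}
\end{proposition}

\begin{proof}
For $z\in Z$ and $n\perp T_zZ$ consider the problem
\[
\gamma''=\nabla W(z+\gamma),\qquad(I-P(z))\gamma(0)=n,\qquad\gamma\in C^2_\kappa(\R_+).
\]
Its linearization at $\gamma=0$ has constant coefficients. Diagonalizing $D^2W(z)$ shows that it is an isomorphism onto $C^0_\kappa\times(T_zZ)^\perp$. By the implicit function theorem, for small $n$ there is a unique small solution. It depends smoothly, or analytically, on $(z,n)$, and $\gamma(0)=n+O(|n|^2)$. Hence $(z,n)\mapsto p=z+\gamma(0)$ parametrizes a neighborhood of $Z$. Set $\Pi(p)=z$ and $\gamma_p=z+\gamma$, and cut $\Pi$ off away from $Z$. By uniqueness, forward translates of $\gamma_p$ belong to the same family when $p$ is close to $Z$. So $\Pi$ is constant along $\gamma_p$.

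By Lemma \ref{conn}$(i)$, for $s_0$ large we have $\Theta(s_0+\cdot)=\gamma_{\Theta(s_0)}$ for all centered minimal connections. Continue $\gamma_p$ backward, and consider the map $p\mapsto\gamma_p(-s_0)$ near the compact set of the points $\Theta(s_0)$. It is injective on this set by Lemma \ref{conn}$(iii)$. A vector in the kernel of its differential gives a bounded Jacobi field on $\R_+$ that vanishes at $0$ and has exponentially decaying derivative. Its extension by zero has $\mathcal Q=0$, so it vanishes by Lemma \ref{pos}. The map is therefore a diffeomorphism onto a neighborhood of $\cK$. Its inverse defines $\Theta_q$ on $\R_+$. The half-line $\R_-$ is treated in the same way.
\end{proof}

Put $\bz=(z^-,z^+)$ and $h(q)=\cE(\Theta_q)-\sigma\ge0$. Then
\begin{equation}\label{gradh}
\nabla h(q)=\Theta_q'(0^-)-\Theta_q'(0^+),\qquad|\Theta_q'(0^\pm)|^2=2W(q),\qquad Dz^\pm(q)\,\Theta_q'(0^\pm)=0 .
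\end{equation}
These follow from the first variation, conservation of energy, and the invariance of the limit under translations.

\begin{definition}
A Lipschitz tangent field $\bX=(X^-,X^+)$ on $\bZ$ is \emph{admissible} if there is a Lipschitz field $Y$ on a neighborhood of $\cK$ such that
\begin{equation}\label{adm}
|Y\cdot\nabla h|+|D\bz\,Y-\bX\circ\bz|^2\le Ch .
\end{equation}
\end{definition}

Sums of admissible fields are admissible, and so are their products with Lipschitz functions.

\subsection{Admissible fields for analytic potentials}

\begin{proposition}\label{an}
Under the hypotheses of Theorem \ref{T3} there is a dense, relatively open set $\cP_0\subset\cP$, whose components are smooth submanifolds, with the following property. Every smooth tangent field with compact support in $\cP_0$, extended by zero to $\cP$, is the restriction of an admissible field.
\end{proposition}

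\begin{proof}
\step1 (\emph{reduction to a function of the endpoints}). By (H.2), $\bZ$ is an analytic manifold. Let $\mathsf t(q)=\frac12(\Theta_q'(0^-)+\Theta_q'(0^+))$. By \eqref{gradh}, $\mathsf t\cdot\nabla h=0$ and $Dz^\pm\mathsf t=\pm\frac12Dz^\pm\nabla h$. Fix $q_0\in\cK$. Choose analytic coordinates $(x,s)$ centered at $q_0$ in which $\mathsf t=\partial_s$, and an analytic chart of $\bZ$ near $\bz(q_0)$. Then
\begin{equation}\label{box}
h=h(x),\qquad\bz(x,s)=\bz_0(x)+\mathbf M(x,s)\nabla h(x),
\end{equation}
with $\bz_0=\bz(\cdot,0)$ and a smooth matrix $\mathbf M$.

Let $F(x,\bw)=h(x)+|\bw-\bz_0(x)|^2$. A null vector $\zeta$ of $D^2_xF$ at $(0,\bz(q_0))$ satisfies $D^2h\,\zeta=0$ and $D\bz\,\zeta=0$. The Jacobi field $\partial_q\Theta_q\,\zeta$ then has no corner at $0$, by \eqref{gradh}, and it tends to zero at both ends. By (H.4), $\zeta$ is parallel to $\mathsf t$, so $\zeta=0$. Hence $D_x^2F$ is positive definite. There are analytic functions $\hat x(\bw)$ and $f(\bw)=F(\hat x(\bw),\bw)\ge0$, and a smooth positive definite matrix $H$, such that locally
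\[
F(x,\bw)=f(\bw)+H(x,\bw)(x-\hat x(\bw))\cdot(x-\hat x(\bw)).
\]
The zeros of $f$ are minimal pairs, and $f(\bz(q))=0$ for $q\in\cK$ near $q_0$.

Suppose that $\bX$ is Lipschitz and $|\bX\cdot\nabla f|\le Cf$. The field $(D\hat x\,\bX,\bX)$ annihilates $x-\hat x(\bw)$, so the derivative of $F$ along it is bounded by $CF$. By Lemma \ref{freeze}, $D^2F$ maps this field to $O(\sqrt F)$. Evaluate both facts at $\bw=\bz_0(x)$, where $F=h$, and set $Y(x)=D\hat x(\bz_0(x))\bX(\bz_0(x))$. We obtain
\[
|Y\cdot\nabla h|\le Ch,\qquad|\bX\circ\bz_0-D\bz_0Y|\le C\sqrt h.
\]
By Lemma \ref{freeze} again, $|\nabla h|+|D^2h\,Y|\le C\sqrt h$. In view of \eqref{box}, the field $(Y(x),0)$ satisfies \eqref{adm} near $q_0$.

Cover $\cK$ by finitely many such neighborhoods. This gives analytic functions $f_i\ge0$, defined near closed coordinate balls $\mathbf B_i\subset\bZ$, with $\cP=\bigcup_i(\{f_i=0\}\cap\mathbf B_i)$. Glue the fields $Y$ by a partition of unity. We conclude that $\bX$ is admissible if $|\bX\cdot\nabla f_i|\le Cf_i$ on $\mathbf B_i$ for all $i$.

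\step2 (\emph{stratification}). Let $E\subset\bZ\times\R$ be the union of $\bZ\times\{0\}$ and of the graphs of the $f_i$ over $\mathbf B_i$. Apply Theorem \ref{strat} to $E$, with these sets and $\cP\times\{0\}$ as subsets. Let $(\bX',X'')$ be a Lipschitz field on $E$ that is tangent to the strata. Then
\[
X''(\bw,0)=0,\qquad X''(\bw,f_i(\bw))=\nabla f_i(\bw)\cdot\bX'(\bw,f_i(\bw)).
\]
The two points are at distance $f_i(\bw)$. So $\bX=\bX'(\cdot,0)$ satisfies $|\bX\cdot\nabla f_i|\le Cf_i$, and it is admissible.

Let $\cP_0$ be the set of points of $\cP$ that have a neighborhood in $\cP$ contained in a single stratum. In any nonempty relatively open subset of $\cP$, a point whose stratum has maximal dimension belongs to $\cP_0$. Hence $\cP_0$ is dense. Consider a smooth tangent field with compact support in a $j$-dimensional component of $\cP_0$. Its extension by zero to $E^j$ is Lipschitz. Extend it to $E$ by Theorem \ref{strat}, and multiply the resulting admissible field by a cut-off that removes it from the rest of $\cP$. A compact set meets finitely many components of $\cP_0$, so the proposition follows.
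\end{proof}

\subsection{Variations of curves}
Fix an admissible $\bX$ and extend it to a bounded Lipschitz map on $\R^{2M}$. Let $O'\subset O$ be a compact neighborhood of $\cK$ on which \eqref{adm} holds and $|\nabla h|^2\le Ch$. Let $\vartheta$ be smooth and even, with $\vartheta=0$ for $|s|\le s_0$ and $\vartheta=1$ for $|s|\ge s_0+1$. Define
\[
\|\phi\|_*^2=\int e^{-\kappa|s|}|\phi|^2,\qquad\|\mathsf c\|^2_{\mathbb H}=\int_\R e^{\kappa|s|}(|\mathsf c|^2+|\mathsf c'|^2),
\]
and let $\mathbb H$ be the Hilbert space given by the second norm. For $q\in O'$ set
\[
J_q=\partial_q\Theta_q\,Y(q),\qquad\zeta_q(s)=Dz^\pm(q)Y(q)\ \text{ for }\pm s>0,\qquad\mathsf c_q=J_q-\vartheta P(\Theta_q)\zeta_q .
\]
By Proposition \ref{broken}, $q\mapsto\mathsf c_q$ is Lipschitz with values in $\mathbb H$. The map $q\mapsto\Theta_q\in L^2(-1,1)$ is a smooth injective immersion, and hence bi-Lipschitz on $O'$. By Kirszbraun's theorem there is a bounded Lipschitz map $\mathsf c\colon L^2(-1,1)\to\mathbb H$ with $\mathsf c(\Theta_q)=\mathsf c_q$.

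For $L\ge1$ and $U\in H^1((-2L,2L);\overline B_R)$ define
\begin{gather*}
\zeta_U(\pm s)=X^\pm\big(\Pi(U(-s)),\Pi(U(s))\big)\ \text{ for }s>0,\qquad V_U=\vartheta P(U)\zeta_U+\mathsf c(U),\\
\mathcal F(U)=\int\varphi(s/L)\big(U'\cdot V_U'+\nabla W(U)\cdot V_U\big)\,ds .
\end{gather*}

\begin{proposition}\label{oned}
We have $|\mathcal F(U)|\le C(1+\cX(U))$. If $U$ is centered, then $|\mathcal F(U)|\le C(\cX(U)+e^{-\kappa L})$.
\end{proposition}

\begin{proof}
The first bound follows from $|P\nabla W|\le CW$ and $\cE(U)\le\sigma+\cX(U)$. For the second we may therefore assume that $\mathcal Y:=\cX(U)+e^{-\kappa L}$ is small. By Lemma \ref{conn}$(ii)$, $q=U(0)$ then lies in $O'$. Write $\Theta=\Theta_q$ and $\phi=U-\Theta$, so that $\phi(0)=0$. Let $z(s)=z^\pm(q)$ for $\pm s>0$.

\step1 We claim that
\begin{equation}\label{coer}
h(q)+\|\phi\|_*^2+\int|\phi'|^2+W(z+\phi)\le C\mathcal Y .
\end{equation}
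Expand $\cE(U)\le\sigma+\cX(U)$ around $\Theta$, and integrate the linear term by parts. With \eqref{G} this gives
\begin{equation}\label{expn}
h(q)+\int\tfrac12|\phi'|^2+W_2(\Theta,\phi)\le C\mathcal Y,\qquad W_2(\Theta,\phi)\ge W(z+\phi)-Ce^{-\kappa|s|}|\phi|^2 .
\end{equation}
It suffices to prove $\|\phi\|_*^2\le C\mathcal Y$. We argue by compactness, as in \cite{Sch}. If the bound fails, there are curves $U_n$ with $\mu_n^2:=\|\phi_n\|_*^2>n\mathcal Y_n$. Then $\mathcal Y_n\to0$. By Lemma \ref{conn}$(ii)$, along a subsequence $U_n$ and $\Theta_{U_n(0)}$ converge to the same minimal connection, so $\mu_n\to0$. By \eqref{expn}, $\phi_n'/\mu_n$ is bounded in $L^2$. Hence $|\phi_n|/\mu_n\le C|s|^{1/2}$, and a subsequence of $\phi_n/\mu_n$ converges locally uniformly to some $\bar\phi$. This limit satisfies $\bar\phi(0)=0$, $\bar\phi'\in L^2$, and $\|\bar\phi\|_*=1$. Divide \eqref{expn} by $\mu_n^2$ and apply Fatou's lemma. We get $\mathcal Q(\bar\phi)\le0$, which contradicts Lemma \ref{pos}.

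\step2 Write $V=V_U$, $J=J_q$, and $\varphi_L=\varphi(\cdot/L)$. Then
\begin{align*}
\mathcal F(U)={}&\int\varphi_L\big(\Theta'\cdot V'+\nabla W(\Theta)\cdot V\big)+\int\varphi_L\big(\phi'\cdot J'+D^2W(\Theta)\phi\cdot J\big)\\
&+\int\varphi_L\big(\phi'\cdot(V-J)'+\mathcal N\big),
\end{align*}
where $\mathcal N=(\nabla W(U)-\nabla W(\Theta))\cdot V-D^2W(\Theta)\phi\cdot J$.

The first integral equals $\nabla h(q)\cdot V(0)+O(e^{-\kappa L})$. Since $\|\mathsf c(U)-\mathsf c_q\|_{\mathbb H}\le C\|\phi\|_*$, we have $V(0)=Y(q)+O(\|\phi\|_*)$. By \eqref{adm} and \eqref{coer}, this integral is $O(\mathcal Y)$. The second integral is $O(e^{-\kappa L})$, because $J$ is a Jacobi field on each half-line and $\phi(0)=0$.

For the third, let $\hat f(s)=|f(s)|+|f(-s)|$. On $|s|\ge s_0$ the curve $\Pi(\Theta)$ is locally constant. Thus $(\Pi(U))'=D\Pi(U)\phi'+(D\Pi(U)-D\Pi(\Theta))\Theta'$. Together with \eqref{adm}, this gives on $|s|\ge s_0$
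\begin{equation}\label{zeta}
|\zeta_U-\zeta_q|\le C\big(\hat\phi+\sqrt{h(q)}\big),\qquad|\zeta_U'|\le C\big(\widehat{\phi'}+e^{-\kappa|s|}\hat\phi\big).
\end{equation}
Since $V-J=\mathsf c(U)-\mathsf c_q+\vartheta(P(U)\zeta_U-P(\Theta)\zeta_q)$, we obtain $\int|(V-J)'|^2\le C\mathcal Y$.

Finally, let $G(p,\phi)=P(p+\phi)(\nabla W(p+\phi)-\nabla W(p))-P(p)D^2W(p)\phi$. Then
\begin{align*}
\mathcal N={}&(\nabla W(U)-\nabla W(\Theta))\cdot(\mathsf c(U)-\mathsf c_q)+(\nabla W(U)-\nabla W(\Theta)-D^2W(\Theta)\phi)\cdot\mathsf c_q\\
&+\vartheta\,G(\Theta,\phi)\cdot\zeta_U+\vartheta\,P(\Theta)D^2W(\Theta)\phi\cdot(\zeta_U-\zeta_q).
\end{align*}
The first two terms have integral $O(\|\phi\|_*^2)$. The function $G$ vanishes to second order at $\phi=0$, and $G(z,\phi)=(P\nabla W)(z+\phi)$. By \eqref{W} and \eqref{G},
\[
|G(\Theta,\phi)|\le CW(z+\phi)+Ce^{-\kappa|s|}|\phi|^2.
\]
Also $|P(\Theta)D^2W(\Theta)|\le Ce^{-\kappa|s|}$. Now \eqref{zeta} and \eqref{coer} give $\int|\mathcal N|\le C\mathcal Y$.
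\end{proof}

\subsection{The transmission condition}
The next proposition, with Proposition \ref{an}, proves Theorem \ref{T3}$(i)$, because there $\dd=0$.

\begin{proposition}\label{trans}
Let $u$ be as in Theorem \ref{T1}, and let $\bX$ be admissible. For a.e.\ $t$, all $a\in C^1(\Gamma_t)$, and all variations $V$ with $\mathbf V=a\,\bX(\bu)$,
\[
|\cL_t(V)|\le C\|a\|_{C^1}\,\dd(t).
\]
\end{proposition}

\begin{proof}
Assume $\|a\|_{C^1}\le1$. Fix $t$ at which Theorem \ref{T1}$(ii)$ and \eqref{Aw} hold and $\liminf_\e\|\dot u_\e(t)\|_{L^2}<\infty$. By Fatou's lemma a.e.\ $t$ qualifies. Pass to a subsequence along which this norm is bounded. Fix $\theta<\delta/3$ and set
\[
\cX(y)=\e\int_{-3\theta}^{3\theta}\big(\lambda_\e+\tfrac12|\nabla'u_\e|^2\big)\,dr,\qquad m_\e=\frac1\e\int_{\Gamma_t}\cX\,dy .
\]
By \eqref{slice} and \eqref{def},
\begin{equation}\label{m}
\limsup_{\e\to0}m_\e\le C\dd(t)+C\int_{\{|r|<3\theta\}}|\nabla u|^2 .
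\end{equation}

\step1 (\emph{centering}). Let $\chi\colon[0,\sigma]\to[0,1]$ be smooth, equal to $0$ below $\sigma/3$ and to $1$ above $2\sigma/3$. Define $r_0(y)$ by
\[
3\theta-r_0(y)=\int_{-3\theta}^{3\theta}\chi(\psi(u_\e(y,r)))\,dr .
\]
Then $r_0\to0$ in $L^1(\Gamma_t)$. The set of $r$ where $\chi'(\psi(u_\e))\ne0$ has length at most $C\e(1+\cX)$. By the Cauchy--Schwarz inequality, $|\nabla r_0|^2\le C\cX(1+\cX)$. Let $\tilde r$ be the truncation \eqref{trunc} of $r_0$, and let $\mathcal B=\{\tilde r\ne r_0\}\cup\{\cX\ge\sigma/12\}$. Then
\begin{equation}\label{bad}
|\nabla\tilde r|\le C,\qquad|\mathcal B|+\int_{\Gamma_t}|\nabla\tilde r|^2\le C\e m_\e .
\end{equation}
In particular $\tilde r\to0$ uniformly. For small $\e$ the curves
\[
U_y(s)=u_\e(y,\tilde r(y)+\e s),\qquad|s|<2L,\quad L=\theta/\e,
\]
are well defined and have excess at most $\cX(y)$.

If $y\notin\mathcal B$, then $U_y$ is centered. Indeed, suppose that $\psi(u_\e(y,r_0))<\sigma/4$. Then $\psi(u_\e)<\sigma/3$ for $-3\theta<r\le r_0$ and slightly beyond $r_0$, which contradicts the definition of $r_0$. The other inequality is symmetric. By Proposition \ref{oned} and \eqref{bad},
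\begin{equation}\label{Fint}
\frac1\e\int_{\Gamma_t}|\mathcal F(U_y)|\,dy\le Cm_\e+o(1).
\end{equation}

\step2 (\emph{testing the equation}). Let $dx=\mathcal J\,dr\,dy$, so that $\partial_r\log\mathcal J=\Delta r$. Define
\[
V_\e(y,r)=a(y)\,\varphi\Big(\frac{r-\tilde r}\theta\Big)V_{U_y}\Big(\frac{r-\tilde r}\e\Big).
\]
This map is uniformly bounded and belongs to $H^1$. Testing \eqref{AC} with $V_\e/\mathcal J$ gives
\begin{equation}\label{test}
\iint\nabla u_\e:\nabla V_\e+\e^{-2}\nabla W(u_\e)\cdot V_\e\,dr\,dy=\iint(\nabla u_\e\nabla\log\mathcal J-\partial_tu_\e)\cdot V_\e\,dr\,dy .
\end{equation}
The bracket on the right equals $A_\e(\nabla\log\mathcal J+B)-\dot u_\e+\eta(\Delta r-\partial_tr)g_\e$. It is bounded in $L^2$ by \eqref{AQ}. So the right-hand side is at most $C_t\sqrt\theta$ in absolute value, with $C_t$ independent of $\theta$ and $\e$.

Next we estimate tangential derivatives. The functions $\bX$, $\Pi$, $P$, and $\mathsf c$ are Lipschitz. The point reflected about $\tilde r$ has normal coordinate $2\tilde r-r$. By the chain rule, for a.e.\ $y$,
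\[
\int|\nabla'V_\e|^2\,dr\le C\theta+C\int_{-3\theta}^{3\theta}|\nabla'u_\e|^2\,dr+C|\nabla\tilde r|^2\Big(\frac1\e+\int_{-3\theta}^{3\theta}|\partial_ru_\e|^2\,dr\Big).
\]
The last bracket is at most $C(1+\cX)/\e$. By \eqref{bad}, $\iint|\nabla'V_\e|^2\le C(\theta+m_\e)$. Hence $|\iint\nabla'u_\e:\nabla'V_\e|\le C(\theta+m_\e)$.

What remains of the left-hand side of \eqref{test} is
\[
\frac1\e\int_{\Gamma_t}a\,\mathcal F(U_y)\,dy+\frac1\theta\iint a\,\varphi'\Big(\frac{r-\tilde r}\theta\Big)\partial_ru_\e\cdot V_{U_y}\,dr\,dy .
\]
The second integral involves only $\theta/2<|r|<3\theta$, where $u_\e\rightharpoonup u$ in $H^1$. There $\mathsf c(U_y)$ tends to zero uniformly. So this integral converges to
\[
I_\theta=\frac1\theta\iint a\,\varphi'\Big(\frac r\theta\Big)\partial_ru\cdot V_0\,dr\,dy,\qquad V_0(y,\pm\rho)=X^\pm\big(u(y,-\rho),u(y,\rho)\big)\ \text{ for }\rho>0.
\]
Collecting these estimates with \eqref{m} and \eqref{Fint}, we get $\limsup_{\theta\to0}|I_\theta|\le C\dd(t)$.

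\step3 The map $V_\theta=a\,\varphi(r/\theta)V_0/\mathcal J$ is a variation of $u(t)$ with the same traces as $V$. By Theorem \ref{T1}$(ii)$, $\cL_t(V)=\cL_t(V_\theta)$. As $\theta\to0$, every term of $\cL_t(V_\theta)$ other than $I_\theta$ tends to zero by dominated convergence.
\end{proof}

\subsection{Convergence to the classical solution}
We prove Theorem \ref{T3}$(ii)$. Take any subsequence as in Theorem \ref{T1}, and let $w=u-v$. It suffices to show that $w=0$ and $\dd=0$. Below, $\|\cdot\|$ is the norm of $L^2(\T)$, and $\|\cdot\|_{H^1}$ refers to $\T\setminus\Gamma_t$.

\step1 (\emph{the test function}). The traces of $v$ range in a compact subset of $\cP_0$. Let $\mathbf P$ be a smooth matrix function on $\R^{2M}$ with the following values on $\cP$: it is the tangent projection of $\cP_0$ multiplied by a cut-off, which has compact support in $\cP_0$ and equals $1$ on that subset. For a map $f$ put
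\[
\mathcal Tf(y,\pm\rho)=\varphi(2\rho/\delta)\big[\mathbf P\big(f(y,-\rho),f(y,\rho)\big)\dot\bv(y)\big]^\pm,\qquad\rho>0,
\]
and let $V=P(u)(\dot v+\mathcal Tu-\mathcal Tv)$. Since $\dot\bv\in T_\bv\cP_0$, this is a variation of $u$ with traces $\mathbf P(\bu)\dot\bv$. Apply Propositions \ref{an} and \ref{trans} to the columns of $\mathbf P$. We obtain $|\cL_t(V)|\le C\dd(t)$.

Set $V_1=V-\dot v=(P(u)-P(v))\dot v+P(u)(\mathcal Tu-\mathcal Tv)$. Since $v$ is smooth on both sides and $u$ is bounded,
\[
\|V_1\|\le C\|w\|,\qquad\|V_1\|_{H^1}\le C\|w\|_{H^1},\qquad|\mathbf V_1|\le C|\bw|.
\]

\step2 (\emph{the linear terms}). Let $\Lambda_t(f)=\int\partial_tv\cdot f+\nabla v:\nabla f$. Integrate by parts and change variables:
\[
\Lambda_t(f)=\int_\T n_t\cdot(f\circ\Phi_t)+\int_{\Gamma_0}\mathbf n_t\cdot(\mathbf f\circ\Phi_t).
\]
By \eqref{hmf} and \eqref{tr}, the smooth fields $n_t$ and $\mathbf n_t$ are normal to $Z$ at $v\circ\Phi_t$ and to $\cP_0$ at $\bv\circ\Phi_t$, respectively. In particular $\Lambda_t(\dot v)=0$. Let $\dot\Lambda_t$ be the functional obtained by differentiating $n_t$ and $\mathbf n_t$ in time. The transport formula, applied to the definition of $\Lambda_t$, gives
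\begin{equation}\label{dL}
\dot\Lambda_t(f)=\int_\T\big((\partial_tv)^{\displaystyle\cdot}+\partial_tv\Div B\big)\cdot f+\int_\T\nabla\dot v:\nabla f+2\cS_t(v,f).
\end{equation}
Now use Lemma \ref{normal} pointwise, with $K=Z$ and with $K=\cP_0$. This is legitimate because $\bu\in\cP$ and $\cP_0$ is relatively open. At points where $w$ or $\bw$ is not small, the resulting bounds are trivial. With the trace inequality we get
\begin{equation}\label{lin}
|\Lambda_t(w)|\le\tfrac14\|\nabla w\|^2+C\|w\|^2,\qquad|\dot\Lambda_t(w)+\Lambda_t(V_1)|\le C\|w\|_{H^1}^2 .
\end{equation}

\step3 (\emph{Gronwall's lemma}). Define
\[
\mathcal G(t)=\cD(u)+\dd-\cD(v)+\int_\T\partial_tv\cdot w=\tfrac12\|\nabla w\|^2+\dd+\Lambda_t(w).
\]
Since $\Lambda_t(\dot v)=0$, we have $\frac d{dt}\cD(v)=-\int\partial_tv\cdot\dot v+\cS_t(v,v)$. Combine this with Lemma \ref{ei}, the transport formula for $\int\partial_tv\cdot w$, and \eqref{dL}. For a.e.\ $t$,
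\[
\mathcal G(t)\le\int_0^t\Big[-\int_\T\partial_tw\cdot\dot w-\int_\T(\partial_tw\cdot\dot v+\nabla w:\nabla\dot v)+\dot\Lambda(w)+\cS(w,w)+C\dd\Big].
\]
Expanding $\cL_t(V)$ with $u=v+w$ and $V=\dot v+V_1$ gives
\[
-\int_\T(\partial_tw\cdot\dot v+\nabla w:\nabla\dot v)=\Lambda_t(V_1)+\int_\T(\partial_tw\cdot V_1+\nabla w:\nabla V_1)-\cL_t(V).
\]
Recall that $\partial_tw=\dot w-\nabla w\,B$. By Step 1 and \eqref{lin},
\[
\tfrac14\|\nabla w(t)\|^2+\dd(t)+\tfrac12\int_0^t\|\dot w\|^2\le C\|w(t)\|^2+C\int_0^t\big(\|w\|_{H^1}^2+\dd\big).
\]
Moreover, $\|w(t)\|^2\le\int_0^t(2\|w\|\|\dot w\|+C\|w\|^2)$. Add a large multiple of this inequality, and absorb $\dot w$ by Young's inequality. Gronwall's lemma yields $w=0$ and $\dd=0$. \qed

\subsection{Final remarks}\label{final}
Well prepared data are easy to construct. Let $v_0$ take values in $Z^\pm$ on $\Omega_0^\pm$ and be smooth up to $\Gamma_0$ on both sides. Suppose that its traces at $y$ are the endpoints of a centered minimal connection $\Theta_y$, with $y\mapsto\Theta_y\in L^\infty$ Lipschitz. Enlarging $R$ if necessary, set
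\[
u_\e(0)=v_0+\varphi(r/\sqrt\e)\big(\Theta_y(r/\e)-v_0^\pm(y)\big)\qquad\text{for }\pm r>0 .
\]
For $|r|\ge2\sqrt\e$ we have $\ell_\e=\frac12|\nabla v_0|^2$. In the remaining layer, $|\nabla'u_\e|$ and $(1-\eta)e_\e$ are bounded. Up to exponentially small terms, the rescaled normal curves are $\Theta_y+\phi$, with $|\phi'|\le C\e$, $|\phi|\le C\e|s|$, and $v_0^\pm(y)+\phi\in Z$. By \eqref{G} their excess is $O(\e^{3/2})$. Hence $\cR_\e(0)=\cD(v_0)+O(\sqrt\e)$.

Analyticity and (H.4) were used only in Proposition \ref{an}. Statements $(i)$ and $(ii)$ of Theorem \ref{T3} therefore hold under (H.1)--(H.3) for every relatively open submanifold $\cP_0$ of $\cP$ whose compactly supported tangent fields extend to admissible ones. The set of isolated points of $\cP$ is an example. In particular, if $\cP$ is finite, $u_\e$ converges to the harmonic map heat flow with Dirichlet conditions on the moving interface for as long as that flow is smooth, however degenerate the connections are.

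\end{document}
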